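# Incremental Vertex Connectivity in Almost-Optimal Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the vertex connectivity $\kappa$ and a minimum vertex cut of a directed or undirected graph under edge insertions in $\kappa\, n^{o(1)}$ amortized time, against an adversary that sees all outputs. The best previous bound was $O(\kappa^3\log^2 n)$, against an oblivious adversary. Under the OMv conjecture our bound is optimal up to subpolynomial factors, for every polynomial relation between $\kappa$ and $n$. Against an adversary that also sees all past random bits we obtain $\kappa^2n^{o(1)}$, again for directed graphs. The previous bound in that model was $O(\kappa^4\log^2 n)$, for undirected graphs only.

## 1. Introduction

A *vertex cut* of a digraph $G$ is a vertex set whose removal leaves a single vertex or a graph that is not strongly connected. The minimum size of a vertex cut is $\kappa(G)$.

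We start with $n$ isolated vertices and receive $m$ edge insertions; the graph stays simple. After each insertion we must provide $\kappa(G)$ and a pointer to a minimum vertex cut, which can be read in time linear in its size. We write $\kappa$ for the final connectivity and assume $\kappa\ge1$, so $m\ge n-1$. An undirected edge is inserted as two opposite arcs, so it suffices to give algorithms for digraphs.

An *oblivious* adversary fixes the insertions in advance. An *output-adaptive* adversary sees all past outputs, including the cuts. A *randomness-adaptive* adversary also sees all past random bits. The notation $\tilde O$ hides powers of $\log n$. "With high probability" means with probability at least $1-n^{-c}$, for any chosen constant $c$.

### Previous results

The best known algorithms are due to Adena, Kern, Henzinger and Rutschmann [AKHR26]. The table compares amortized times per insertion.

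| Adversary | [AKHR26] | This paper (directed or undirected) |
|---|---|---|
| oblivious | $O(\kappa^3\log^2n)$ | $\min\{\kappa n^{o(1)},\tilde O(\kappa^2)\}$ |
| output-adaptive | $O(\kappa^4\log^2n)$, undirected only | $\min\{\kappa n^{o(1)},\tilde O(\kappa^2)\}$ |
| randomness-adaptive | $O(\kappa^4\log^2n)$, undirected only | $\min\{\kappa^2 n^{o(1)},\tilde O(\kappa^3)\}$ |

Their first bound also holds against an output-adaptive adversary if no cut is reported. They prove an OMv lower bound of $\Omega(\kappa^{3-\varepsilon}/m)$ per insertion. Since $m=\Omega(n\kappa)$, this is trivial for $\kappa\le\sqrt n$.

A single static computation of $\kappa$ takes $m^{1+o(1)}$ time in undirected graphs [LNP+21]. In digraphs it takes $\tilde O(m\kappa^2)$ time [FNY+20] or $\min\{m^{1+o(1)}\kappa,n^{2+o(1)}\}$ time [CMT26]. The recent static and incremental results on directed minimum cut [FLSW26, SXZ26] concern edge cuts.

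### New results

**Theorem 1.** Against an output-adaptive adversary, the vertex connectivity and a minimum vertex cut of a digraph can be maintained in total time $m\cdot\min\{\kappa n^{o(1)},\tilde O(\kappa^2)\}$.

**Theorem 2.** Against a randomness-adaptive adversary, they can be maintained in total time $m\cdot\min\{\kappa^2n^{o(1)},\tilde O(\kappa^3)\}$.

In both theorems, with high probability all outputs are correct and the time bound holds. Neither $m$ nor $\kappa$ has to be known in advance.

**Theorem 3.** Fix $0<\gamma\le1$ and $\varepsilon>0$, and assume the OMv conjecture. No algorithm maintains the vertex connectivity and a minimum vertex cut against an output-adaptive adversary, with success probability $2/3$, in total time $O(m\kappa^{1-\varepsilon})$. This holds even for undirected graphs with $\kappa=\Theta(n^\gamma)$.

Theorem 1 is therefore almost optimal. Its total time also matches the $m^{1+o(1)}\kappa$ bound of [CMT26] for one static computation.

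Two limitations remain. Theorem 2 is a factor $\kappa$ above the lower bound. We also do not optimize logarithms, so for polylogarithmic $\kappa$ the bounds of [AKHR26] may be smaller where they apply.

### Techniques

As in [AKHR26], we sample sources, route flow locally from each, and watch a paused search in the residual network. Local cut detection with random flow endpoints is due to [FNY+20]. We add three ingredients.

1. **Local flows in almost-linear time (Section 3).** We run an interior point method on a network that is discovered as the method proceeds. A node is explored only after it absorbs enough flow, and part of that flow is then locked in place. The potential function and its incremental use come from [CKL+22, BLS23, CKL+24]. Degree-proportional sink capacities come from earlier local flow algorithms [OZ14, NSY19].
2. **Flows that survive increases of $\kappa$ (Section 4).** Each flow is stored in blocks that are rebuilt like a binary counter, in the style of [BS80].
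3. **No union bound over cuts (Section 6).** Against the strongest adversary we protect only a family of disjoint sets at a time. These are the *halos* used in network design [KN05, FL12].

## 2. Preliminaries

### Fragments

For $L\subseteq V$, let $N[L]$ consist of $L$ and its out-neighbours. Put $N(L)=N[L]\setminus L$ and $\operatorname{vol}(L)=\sum_{v\in L}|N[v]|$. Let $G^R$ be the reverse graph. We call $G$ and $G^R$ the two *directions*.

Our algorithms keep an integer *level* $k\le\kappa(G)$, initially $0$. If $k$ reaches $n-1$, the graph is complete; we output the first $n-1$ vertices and stop. So assume $k\le n-2$.

For nonempty $L$, either $N[L]=V$ or $N(L)$ is a vertex cut. Hence
$$|N(L)|\ge k\quad\text{if } N[L]\ne V\text{ or }|L|\le n-k. \tag{1}$$

A *fragment* is a nonempty set $L$ with $N[L]\ne V$ and $|N(L)|=k$. Fragments exist exactly when $k=\kappa(G)$, and then $N(L)$ is a minimum vertex cut. A fragment is *small* if $|L|\le(n-k)/2$.

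**Lemma 4.**

(a) If $L$ is a fragment of $G$, then $V\setminus N[L]$ is a fragment of $G^R$ of size $n-k-|L|$, and its closed neighbourhood in $G^R$ misses $L$. In particular, one of these two fragments is small.

(b) If fragments $L,L'$ intersect and $|L\cup L'|<n-k$, then $L\cap L'$ and $L\cup L'$ are fragments. For intersecting fragments, the size condition holds if both are small, or if $N[L\cup L']\ne V$.

(c) A current fragment $L$ was a fragment, with the same $N[L]$, at all earlier times at the same level.

*Proof.* (a) No arc goes from $L$ to $V\setminus N[L]$. So the neighbourhood of the latter set in $G^R$ lies in $N(L)$. Apply (1).

(b) The function $|N(L)|=|N[L]|-|L|$ is submodular, so $|N(L\cap L')|+|N(L\cup L')|\le2k$. By (1), both terms equal $k$. Also $|N[L\cup L']|<n$. The size condition is immediate for intersecting small fragments, and follows from (1) if $N[L\cup L']\neq V$.

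(c) The earlier neighbourhood is a subset of the current one, and has size at least $k$ by (1). ∎

### Preflows

In a network with capacities $c$, write $c(A)$ for the total capacity of the arcs leaving a node set $A$. A *$d$-preflow from $s$* is a vector $0\le f\le c$ whose *absorption*
$$a_f(y)=d\cdot[y=s]+\operatorname{inflow}(y)-\operatorname{outflow}(y)$$
is nonnegative at every node. Put $a_f(A)=\sum_{y\in A}a_f(y)$. The residual capacities $c_f$ satisfy
$$c_f(A)=c(A)-d+a_f(A)\qquad(s\in A). \tag{2}$$
Adding a $d'$-preflow of the residual network to $f$ gives a $(d+d')$-preflow, and the absorptions add.

The *split network* of $G$ has nodes $v^-,v^+$ for each $v\in V$. It has an arc $(v^-,v^+)$ of capacity $1$ for each $v$, and an arc $(u^+,v^-)$ of infinite capacity whenever $v\in N[u]$. Define
$$\hat L=\{v^+:v\in L\}\cup\{v^-:v\in N[L]\},$$
so that $c(\hat L)=|N(L)|$.

Conversely, for a node set $A$ let $L_A=\{v:v^+\in A\}$ and $S_A=\{v:v^-\in A,\ v^+\notin A\}$. Then
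$$c(A)<\infty\ \Longrightarrow\ \widehat{L_A}\subseteq A,\quad N(L_A)\subseteq S_A,\quad c(A)=|S_A|. \tag{3}$$
In particular, $c(A)\ge\kappa(G)$ whenever $z^+\in A$ and $r^-\notin A$ for some vertices $z,r$.

Give the nodes weights $W(v^+)=|N[v]|+1$ and $W(v^-)=1$. Weights never decrease, and
$$W(\hat L)\le3\operatorname{vol}(L). \tag{4}$$
If $f$ is an integral preflow from some $z^+$ and $a_f(y)=0$, then at most $W(y)$ residual arcs leave $y$. For $y=v^-$ this holds because its inflow and outflow are both $0$ or both $1$.

### Cited tools

**(T1) Maximum flow** [BCK+23]. In a network with $M$ arcs and polynomially bounded integer capacities, an integral maximum flow can be found deterministically in $M^{1+o(1)}$ time.

**(T2) Flow rounding** [KP15]. A fractional flow with integer demands can be randomly rounded in near-linear time to an integral flow with the same demands. Each arc value is rounded up or down and keeps its expectation.

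**(T3) Min-ratio cycle solver** [CKL+24, Theorem 3.8]; see also [KMPS26, Theorem 5.2]. There are a number $\chi=M^{o(1)}$, $\chi\geq1$, and a deterministic data structure with parameters $q,\Gamma,\epsilon>0$ that behaves as follows.

It maintains a flow $x$ on a graph with at most $M$ nodes and arcs. Each arc has a gradient $\bar g_e$ and a length $\bar\ell_e>0$; gradients, lengths and inverse lengths are quasi-polynomially bounded. Circulations may have entries of either sign, and $\|\Delta\|_{\bar\ell}=\sum_e\bar\ell_e|\Delta_e|$. There are three operations.

- *Insert* adds an arc with flow $0$.
- *Step* requires a nonzero circulation $\Delta^*$ with $\bar g^\top\Delta^*\le-\chi q\|\Delta^*\|_{\bar\ell}$ to exist. It adds to $x$ a circulation $\Delta$ with $\bar g^\top\Delta=-\Gamma$ and $\|\Delta\|_{\bar\ell}\le\Gamma/q$. It then reports some arcs together with their flows. Afterwards every arc satisfies $\bar\ell_e|x_e-\bar x_e|\le\epsilon$, where $\bar x_e$ is its last reported flow, initially $0$.
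- *Update* changes the length and gradient of an arc that has just been reported.

A run with $J$ steps takes time $O\big(\chi\,(M+J+J\Gamma/(q\epsilon))\big)$. We use the arithmetic model of [CKL+24].

The $\tilde O(\kappa^2)$ and $\tilde O(\kappa^3)$ bounds use none of these three tools.

## 3. Local flows in almost-linear time

**Lemma 5.** Let $H$ be a network with capacities in $\mathbb Z_{>0}\cup\{\infty\}$, and let $w(y)=\max\{1,\operatorname{outdeg}_H(y)\}$. We access $H$ by reading $w(y)$ and listing the arcs leaving $y$.

Let $s\ne t$ be nodes and let $d,P\ge1$ be integers. Suppose every node set containing $s$ but not $t$ has outgoing capacity at least $d$. Then we can find a $d$-preflow $h$ from $s$, supported on $O(dP)$ arcs, with
$$a_h(y)\le w(y)/P\qquad\text{for all }y\ne t.$$
The algorithm is deterministic, inspects $O(dP)$ nodes and arcs, and takes $(dP)^{1+o(1)}$ further time.

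*Proof.* Put $D=dP$ and replace each capacity $c_e$ by $\min\{Pc_e,D\}$. Every set containing $s$ but not $t$ now has outgoing capacity at least $D$. Set
$$M=30D,\qquad\eta=\frac1{4M},\qquad\alpha=\frac1{10\ln M}.$$

**The working network.** It consists of:

- the *seen* nodes of $H$, each of which is *open* or *closed*, and a new node $\omega$;
- all arcs of $H$ that leave open nodes;
- a *sink arc* $(y,\omega)$ for each seen node $y$;
- a *return arc* $(\omega,s)$, which has index $0$.

Initially only $s$ is seen, and it is closed. Opening a node adds its outgoing arcs. Their previously unseen heads become seen and closed. The node $t$ is never opened.

We keep a circulation $x$, initially zero. New arcs get flow $0$. Each arc $e\ne0$ must have $x_e$ in the following interval $(b_e,u_e)$.

| Arc | Interval |
|---|---|
| arc of $H$ | $(-\eta,\ c_e)$ |
| sink arc of a closed node | $(-\eta,\ 2D)$ |
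| sink arc of an open node $y$ | $(w(y)/8,\ w(y))$ |

The *slacks* of $e$ are $\sigma_e^-=x_e-b_e$ and $\sigma_e^+=u_e-x_e$. The *gap* is $D-x_0$. Define the potential
$$\Phi(x)=8M\ln(D-x_0)+\sum_{\text{slacks }\sigma}\sigma^{-\alpha}.$$
Its gradient $g$, and the lengths $\ell$ that we use, are
$$g_e=\alpha\big((\sigma_e^+)^{-1-\alpha}-(\sigma_e^-)^{-1-\alpha}\big),\qquad \ell_e=\alpha\big((\sigma_e^+)^{-1-\alpha}+(\sigma_e^-)^{-1-\alpha}\big)$$
for $e\ne0$, and $-g_0=\ell_0=8M/(D-x_0)$.

**The algorithm.** Run (T3) with
$$q=\frac1{4\chi},\qquad\epsilon=\frac{\alpha q}{24},\qquad\Gamma=q\epsilon.$$
Give it $M$ nodes at the start and assign them as needed. The stored values $\bar g_e,\bar\ell_e$ are the values of $g_e,\ell_e$ at $\bar x_e$. While $D-\bar x_0>1/2$, do the following.

1. Call Step.
2. Open each closed node $y\ne t$ whose sink arc was reported with flow at least $w(y)/4$.
3. Update the reported arcs, using their current intervals, and insert the new arcs.

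We prove by induction on the steps that all slacks stay positive, the gap stays at least $1/4$, the network has at most $M$ nodes and arcs, and the requirement of Step holds.

**(i) A step changes little.** Let $x'$ lie on the segment from $x$ to $x+\Delta$. Then $\bar\ell_e|x'_e-\bar x_e|\le2\epsilon$ for every arc $e$.

Every slack $\bar\sigma$ at $\bar x$ is at most $M$, because open nodes have $w(y)\le10D$ by (ii). So $\bar\sigma^{-\alpha}\ge1/2$, and $\bar\ell_e\ge\alpha/(2\bar\sigma)$ for both slacks of $e$. The same inequality holds for the return arc, with the gap in place of $\bar\sigma$.

Hence all slacks and the gap at $x'$ are within relative error
$$4\epsilon/\alpha=q/6\le1/24$$
of their values at $\bar x$. The slacks stay positive and the gap stays at least $1/4$. Since $1+\alpha\le2$, we also obtain
$$|g_e(x')-\bar g_e|\le\tfrac q2\,\bar\ell_e,\qquad|\ell_e(x')-\bar\ell_e|\le\tfrac q2\,\bar\ell_e. \tag{5}$$
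Integrating along the segment gives
$$\Phi(x+\Delta)-\Phi(x)\le-\Gamma+\tfrac q2\cdot\tfrac\Gamma q=-\Gamma/2. \tag{6}$$

**(ii) Few nodes are opened.** Before a step, the sink arc of a closed node $y\ne t$ has $\bar x_e<w(y)/4$. By (i), its flow after the step is at most $w(y)/2$. So when $y$ is opened, both new slacks of this arc are at least $1/8$.

The sink flows sum to $x_0<D$, and each is at least $-\eta$. Let $Y$ be the set of open nodes, including those now being opened. Then $w(Y)/8\le D+M\eta$, so $w(Y)\le10D$. After the openings there are at most $2w(Y)+2\le M$ arcs and at most $w(Y)+2\le M$ nodes.

**(iii) The potential is bounded.** Insertions and openings create at most $4M$ slacks in total, counting the initial ones. Each is at least $\eta$ when created, so it adds at most $\eta^{-\alpha}\le2$ to $\Phi$. Together with (6), this gives $\Phi\le8M\ln D+8M$ at all times. Since the gap is at least $1/4$,
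$$\sum_\sigma\sigma^{-\alpha}\le8M\,(\ln(4D)+1)\le8M\ln M. \tag{7}$$
Every slack is therefore at least $\exp(-O(\log^2M))$, so the numbers are bounded as (T3) requires. Since $\Phi\ge-8M\ln4$, the number of steps is $O(M\log M/\Gamma)=M^{1+o(1)}$.

**(iv) Locking flow does not reduce the optimum.** We claim that the working network always has a circulation $x^*$ with $x^*_0=D$ and $b_e\le x^*_e\le u_e$ for all $e\ne0$.

Among the circulations satisfying these closed bounds and $x_0^*\le D$, choose one maximizing $x_0^*$. This set is compact and contains $x$. Suppose $x_0^*<D$.

Let $A$ be the set of nodes reachable from $s$ using arcs of $H$ in the working network, forwards when $x_e^*<u_e$ and backwards when $x_e^*>b_e$. Every sink arc leaving $A$ is at its upper bound, since otherwise we could increase $x_0^*$.

No sink arc carries $2D$, because the sink flows sum to less than $D$ and each is at least $-\eta$. So every node of $A$ is open. Consequently $t\notin A$, and all arcs of $H$ leaving $A$ are present and saturated. The present arcs of $H$ entering $A$ carry $-\eta$, and the sink arcs leaving $A$ carry positive flow. Conservation on $A$ gives $x_0^*\ge c(A)\ge D$, a contradiction.

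**(v) The requirement of Step holds.** Let $\Delta^*=x^*-x$. For $e\ne0$, let $\sigma$ be the slack of $e$ that $\Delta^*_e$ decreases (either slack if $\Delta_e^*=0$). Then $|\Delta_e^*|\le\sigma$, so
$$g_e\Delta_e^*+\ell_e|\Delta_e^*|=2\alpha\sigma^{-1-\alpha}|\Delta_e^*|\le2\alpha\sigma^{-\alpha}.$$
For the return arc, $-g_0\Delta_0^*=\ell_0|\Delta_0^*|=8M$. By (7),
$$g^\top\Delta^*+\tfrac12\|\Delta^*\|_\ell\le-4M+16\alpha M\ln M<0.$$
The bounds (5) also hold at the current point $x$, and $q/2\le1/8$. Therefore
$$\bar g^\top\Delta^*\le\left(-\tfrac12\cdot\tfrac78+\tfrac18\right)\|\Delta^*\|_{\bar\ell}\le-\tfrac14\|\Delta^*\|_{\bar\ell}=-\chi q\|\Delta^*\|_{\bar\ell}.$$
This completes the induction. By (iii) and (T3), the loop takes $M^{1+o(1)}$ time.

**(vi) Extracting an exact flow.** At termination, $x_0\ge D-1/2$. Delete the return arc and replace all lower bounds by $0$. Give the sink arc of each $y\ne t$ capacity $\min\{w(y),D\}$, and that of $t$, if seen, capacity $D$.

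Consider an $s$–$\omega$ cut with no outgoing arc of capacity $D$. By (ii) and the intervals, $x$ is at most the capacity on each outgoing arc. It is at least $-\eta$ on each incoming arc. So the cut has capacity at least $x_0-M\eta>D-1$.

Capacities are integers, so every $s$–$\omega$ cut has capacity at least $D$. Find a flow of value $D$ by (T1) and divide it by $P$. Its restriction to $H$ is the required preflow. ∎

## 4. Monitors

Let $\xi=n^{o(1)}$ be such that Lemma 5 takes $\tilde O(dP\xi)$ time in all our calls, in which $dP=O(n^4)$. Define
$$T(k)=(k+1)\cdot\min\{\xi,\,k+1\}.$$

Fix distinct vertices $z,r$. All preflows in this section start at $z^+$ in the split network. We store their nonzero entries in balanced search trees. The residual arcs leaving a node can then be counted in $\tilde O(1)$ time and listed in $\tilde O(1)$ time each.

**Lemma 6.** Let $f$ be an integral $j$-preflow, and let $d,P\ge1$ be integers with $j+d\le\kappa(G)$. In time $\tilde O(P\,T(d))$ we can change $f$ into a random integral $(j+d)$-preflow $f'$ with the following property. For every node set $A$ with $r^-\notin A$ and $a_f(A)=0$,
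$$\Pr[a_{f'}(A)>0]\le W(A)/P.$$

*Proof.* By (2) and (3), every set containing $z^+$ but not $r^-$ has residual outgoing capacity at least $\kappa(G)-j\ge d$. We use the faster of two methods.

*Time $\tilde O(dP\xi)$.* Apply Lemma 5 to the residual network with $s=z^+$ and $t=r^-$. Regard absorption as flow to a common sink, round by (T2), and add the result to $f$. On $A$ we have $w\le W$, so $\mathbb E[a_{f'}(A)]\le W(A)/P$. Absorptions are nonnegative integers, so Markov's inequality gives the claim.

*Time $\tilde O(d^2P)$, as in [FNY+20].* Repeat the following $d$ times. Search the residual network from $z^+$ until $r^-$ is reached or $dP$ arcs have been scanned. One of these happens, because $r^-$ is reachable. In the first case send one unit to $r^-$. In the second case send one unit to the tail of a uniformly random scanned arc.

While $A$ absorbs nothing, at most $W(A)$ residual arcs have their tail in $A$. So each repetition is the first to end in $A$ with probability at most $W(A)/(dP)$. ∎

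A *monitor* has a direction, a source $z$, a root $r$ and an integer budget $\nu$. It may be created at any time. It maintains a flow and a search.

**The flow.** The monitor holds an integral $k$-preflow $f$, stored as a stack of *blocks*. A block is the change made by one call of Lemma 6 with $P=6\nu\lceil\log_2n\rceil$. The block values $d$ are the powers of two in the binary expansion of $k$, with the largest at the bottom.

At creation, we build the blocks from the bottom up. When $k$ increases to an odd multiple of $2^i$, we undo the top blocks, of values $1,2,\dots,2^{i-1}$, and build one block of value $2^i$. Edge insertions do not change $f$, and every bottom part of the stack remains a preflow.

**The search.** At creation and after each increase of $k$, the monitor starts a new search for the set $X$ reachable from $z^+$ in the residual network. It resumes this search whenever an arc is inserted with its tail in $X$.

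The search is abandoned as soon as $X$ contains $r^-$, or contains a node of positive absorption, or has $W(X)>3\nu$. These conditions are checked before scanning the arcs of a new node. After abandoning the search the monitor is *dead* until $k$ increases. Otherwise it is *live*, and it stores $L_X$ and $S_X$ in sorted order.

A monitor is *clear of* a vertex set $U$ if $r\notin N[U]$ and $a_f(\hat U)=0$.

**Lemma 7.** Suppose $k\le\kappa(G)$ at all times.

(a) For a live monitor, $L_X$ is a fragment, $z\in L_X$, $r\notin N[L_X]$, and $S_X=N(L_X)$.

(b) Let $L\ni z$ be a fragment with $\operatorname{vol}(L)\le\nu$. If the monitor is clear of $L$, then it is live and $L_X\subseteq L$.

(c) Fix the insertions and the increases of $k$ up to some moment, independently of the monitor's random choices. Fix a set $U$ that at this moment satisfies $\operatorname{vol}(U)\le\nu$ and $r\notin N[U]$. Then the monitor is clear of $U$ at this moment with probability at least $1/2$.

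(d) The total time spent on the monitor up to level $k$ is $\tilde O(\nu\,T(k))$.

*Proof.* (a) We have $c_f(X)=0$ and $a_f(X)=0$, so $c(X)=k$ by (2). By (3), $r\notin N[L_X]$ and $N(L_X)\subseteq S_X$, where $|S_X|=k$. By (1), this inclusion is an equality.

(b) By (2), $c_f(\hat L)=k-k+0=0$. So every node reachable from $z^+$ lies in $\hat L$. Within a level, the reachable set and the weights only grow. The set $\hat L$ avoids $r^-$, absorbs nothing, and has weight at most $3\nu$ by (4). Hence the current search was never abandoned.

(c) Let $A=\hat U$, taken at the given moment. The stack then has at most $\lceil\log_2n\rceil$ blocks, built at fixed times. At each of those times $W(A)\le3\nu$. By Lemma 6, each block is the lowest one with absorption in $A$ with probability at most $3\nu/P$. These probabilities sum to at most $1/2$.

(d) A block of value $d\le k$ is built at most $1+k/d$ times. Since $T(d)/(d+1)$ is nondecreasing, building and undoing all blocks costs $\tilde O(\nu\,T(k))$.

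For each vertex $u$ we keep a list of the live monitors with $u^+\in X$. An inserted arc with tail $u$ is passed only to these monitors, and it increases $W(X)$ for each of them. So the search costs $\tilde O(\nu)$ per level, including all work caused by insertions. ∎

### Sampling monitors

A *random root for $z$* is a uniform vertex of $V\setminus N[z]$. With adjacency sets stored in balanced trees, it can be drawn in $\tilde O(1)$ time. If $N[z]=V$, no monitor with a random root is created.

Suppose the root is drawn at a level that is at least $k_0$, so that there are at most $n-k_0$ candidates. Let $U\ni z$ be a fixed set that is a small fragment at level $k$, at the same time or later. All vertices of $V\setminus N[U]$ were candidates, and there are at least $(n-k)/2$ of them. Hence
$$\Pr[r\notin N[U]]\ge\frac{n-k}{2(n-k_0)}. \tag{8}$$

A *trial for $(z,\nu)$* creates, with probability $1/\nu$, a monitor with source $z$, budget $\nu$ and a random root. All trials and monitors use independent randomness. Let $\Lambda$ be a sufficiently large constant multiple of $\lceil\log_2 n\rceil$.

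## 5. Proof of Theorem 1

### A canonical output

Give each fragment $L$ of $G$ or $G^R$ the key $(|L|,\text{direction},\min L)$, ordered lexicographically. By Lemma 4(a), a fragment of minimum size is small. By Lemma 4(b), distinct fragments of minimum size in the same direction are disjoint. So exactly one fragment has the smallest key. We call it *canonical*; it depends only on the current graph.

### The algorithm

The algorithm works in epochs. At the start of an epoch, it discards all monitors and records $\mu_0=\operatorname{vol}(V)$ and $k_0=k$. A new epoch starts as soon as $\operatorname{vol}(V)>2\mu_0$ or $n-k<(n-k_0)/2$. There are $O(\log n)$ epochs.

For each direction, each vertex $z$ and each power of two $\nu\le4\mu_0$, perform $\Lambda|N[z]|$ trials for $(z,\nu)$ at the start of the epoch. Perform $\Lambda$ more whenever $N[z]$ gains a vertex.

Keep the live monitors in a priority queue, ordered by the key of $L_X$. After each insertion:

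1. Update the monitors and perform the new trials.
2. While no monitor is live and $k<n-1$, increase $k$ and update all monitors.
3. Output $k$ and the sorted set $S_X$ of the first monitor in the queue.

### Correctness for a fixed insertion sequence

Consider the *ideal run*, in which the loop in step 2 continues exactly while $k<\kappa(G)$. Its levels and epochs depend only on the insertion sequence.

Fix an output time with $k=\kappa(G)\le n-2$. Let $L$ be the canonical fragment, and let $\nu$ be the power of two with
$$\operatorname{vol}(L)\le\nu<2\operatorname{vol}(L)\le4\mu_0.$$
In the direction of $L$, the current epoch has performed $\Lambda\operatorname{vol}(L)$ trials with source in $L$ and budget $\nu$. By (8) and Lemma 7(c), each of them independently yields a monitor that is now clear of $L$ with probability at least
$$\frac1\nu\cdot\frac14\cdot\frac12.$$
The probability that none does is at most $e^{-\Lambda/16}$.

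By Lemma 7(a) and (b), such a monitor is live and holds a fragment contained in $L$. By minimality, this fragment is $L$. There are at most $n^2$ output times. So with high probability the ideal run outputs the cut of the canonical fragment every time.

On this event the real run coincides with the ideal run. Indeed, while $k<\kappa(G)$ no monitor is live, by Lemma 7(a). When $k=\kappa(G)\le n-2$, some monitor is live.

### Running time

In one epoch, the expected number of monitors with budget $\nu$ is $O(\Lambda\mu_0/\nu)$. Since $\nu\le4\mu_0$, a Chernoff bound gives the same estimate with high probability. Apply Lemma 7(d) and sum over the $O(\log n)$ budgets and $O(\log n)$ epochs. The total is $\tilde O(m\,T(\kappa))$. The trials and the priority queue fit within this bound.

### Output-adaptive adversaries

Fix the adversary's own random choices. Feeding it the canonical outputs produces one fixed insertion sequence. With high probability, the algorithm gives the canonical outputs on that sequence within the time bound. On this event, induction on the insertions shows that the actual interaction produces exactly that sequence. ∎

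## 6. Proof of Theorem 2

We show how to handle one level $k\le\kappa(G)$ in time $\tilde O(m\,T(k))$, finishing only when no fragment remains. Summing over $k\le\kappa$ proves the theorem.

The algorithm waits for an insertion only while some monitor is live. By Lemma 7(a), that monitor supplies a correct output.

### Cores and halos

Fix a direction. We consider two types of family $\mathcal F$, each with a fixed ground set $Q$ that contains all its members.

- **Small type.** $\mathcal F$ consists of the small fragments, and $Q=V$. Monitors use random roots.
- **Rooted type.** For a fixed vertex $r$, $\mathcal F$ consists of the fragments $L$ with $r\notin N[L]$. The set $Q$ is $\{v:r\notin N[v]\}$, taken when we begin work on this family. All monitors, including those created by trials, use the root $r$.

By Lemma 4(c), $\mathcal F$ only loses members during the level. Any fragment contained in a member is a member. By Lemma 4(b), a nonempty intersection of two members is a member.

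A *core* is a minimal member of $\mathcal F$. Cores are pairwise disjoint. Every later core contains a current core, so the number of cores never increases.

The *halo* $U(C)$ of a core $C$ is the union of all members that contain $C$ and no other core.

**Lemma 8.** Distinct cores have disjoint halos. For the rooted type, every halo belongs to $\mathcal F$. For the small type, every halo with at most $(n-k)/2$ vertices belongs to $\mathcal F$.

*Proof.* Suppose a member whose only core is $C$ meets a member whose only core is $C'$. Their intersection is a member, so it contains a core. That core equals both $C$ and $C'$.

For the other claims, form the halo by adding its defining members one at a time. They all contain $C$, so Lemma 4(b) applies at each addition. ∎

**Lemma 9.** For the current graph, all cores can be found with high probability in time $\tilde O(\operatorname{vol}(Q)\,T(k))$.

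*Proof.* For each $z\in Q$ and each power of two $\nu\le2\operatorname{vol}(Q)$, perform $\Lambda|N[z]|$ fresh trials for $(z,\nu)$. The calculations in Section 5 give the time bound. They also show that a fixed core is held by some monitor with probability at least $1-e^{-\Lambda/16}$. There are at most $n$ cores, so with high probability all of them are held.

Go through the held sets that belong to $\mathcal F$ in order of increasing size. Keep a set if it is disjoint from those already kept. Cores are disjoint, and every other member properly contains a core. So exactly the cores are kept. ∎

### Reducing the number of cores

The procedure $\mathrm{Reduce}(\mathcal F)$ repeats the following *phase*.

1. Discard all monitors. Find the cores by Lemma 9, and discard the monitors used for this. Let $p$ be the number of cores.
2. For the rooted type, stop if $p=0$. For the small type, stop and return the cores if $p<16n/(n-k)$.
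3. Put $\mu=\operatorname{vol}(Q)$ and $\nu=\lceil16\mu/p\rceil$. Choose a vertex $z_C$ in each core $C$. Create $\Lambda$ independent monitors with source $z_C$ and budget $\nu$.
4. Process insertions until all these monitors are dead.

Since $p\le\mu$, we have $p\nu=O(\mu)$. So a phase takes time $\tilde O(\mu\,T(k))$.

Call a phase *successful* if step 1 succeeds and, when step 3 is reached, the following holds immediately after it:

> For every core $C$ with $U(C)\in\mathcal F$ and $\operatorname{vol}(U(C))\le\nu$, some monitor with source $z_C$ is clear of $U(C)$.

No insertion occurs during steps 1–3, and their randomness is fresh. By Lemma 7(c), and by (8) with $k_0=k$ for the small type, each of these monitors is clear of its halo with probability at least $1/4$. So a phase is successful with high probability, conditional on the entire past. Nothing the adversary does in step 4 affects this event.

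**Lemma 10.** After a successful phase that reaches step 4, either $\operatorname{vol}(Q)>2\mu$, or at most $5p/8$ cores remain.

*Proof.* Suppose $\operatorname{vol}(Q)\le2\mu$ at the end. The old cores and their halos are the vertex sets defined at the start of the phase.

Call an old core *bad* if its halo has volume greater than $\nu$ at the end of the phase. For the small type, also call it bad if its halo has more than $(n-k)/2$ vertices. Halos are disjoint. So the first condition applies to at most $2\mu/\nu\le p/8$ cores, and the second to at most $2n/(n-k)\le p/8$. The number $\beta$ of bad cores is thus at most $p/4$.

Let $L$ be a new core that contains exactly one old core $C$. Then $z_C\in L\subseteq U(C)$. Suppose $C$ is not bad. By Lemma 8 and success, some monitor with source $z_C$ was clear of $U(C)$ at the start, and hence clear of $L$.

The flow of this monitor has not changed, and by Lemma 4(c) neither has $N[L]$. So it is still clear of $L$. Moreover $\operatorname{vol}(L)\le\nu$. By Lemma 7(b) the monitor is live, contradicting the end of step 4.

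Every new core therefore contains a bad old core or at least two old cores. New cores are disjoint, so there are at most $\beta+(p-\beta)/2\le5p/8$ of them. ∎

Since $p\le n$ and $\operatorname{vol}(Q)\le n^2$, the procedure stops after $O(\log n)$ successful phases.

### Finishing a level

Run Reduce on the small fragments of $G$. Choose one vertex from each returned core, obtaining a set $Z$ with $|Z|<16n/(n-k)$. For the rest of the level, every small fragment of $G$ meets $Z$.

For each $z\in Z$, run Reduce on the rooted family of $G^R$ with root $z$. That family is then empty. By Lemma 4(a), no fragment of $G$ contains $z$. After all these runs, $G$ has no small fragment.

Repeat with $G$ and $G^R$ exchanged. By Lemma 4(a) and (c), no fragment remains. Hence $\kappa(G)\ge k+1$, and we increase $k$.

Each run of small type costs $\tilde O(m\,T(k))$. For the rooted runs there are two cases.

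- If $k\le n/2$, there are $O(1)$ of them, each costing $\tilde O(m\,T(k))$.
- If $k>n/2$, then $m=\Omega(n^2)$. A root has at least $k$ in-neighbours, so $|Q|<n-k$ and $\operatorname{vol}(Q)\le(n-k)n$. The $O(n/(n-k))$ rooted runs together cost $\tilde O(n^2\,T(k))=\tilde O(m\,T(k))$.

There are polynomially many phases over all levels. By a union bound, all of them are successful with high probability. ∎

## 7. Proof of Theorem 3

In the OuMv problem we are given an $n_0\times n_0$ Boolean matrix $A$, followed online by $n_0$ pairs of vectors $(u,v)$. We must output the Boolean product $u^\top Av$ before seeing the next pair. Under the OMv conjecture, this cannot be done in time $O(n_0^{3-\delta})$ with error probability at most $1/3$, for any $\delta>0$ [HKNS15, Section 2].

We use a matching gadget in the style of Dahlgaard [Dah16] and the correspondence between vertex covers and vertex cuts from [AKHR26]. The new step is to run many gadgets in one graph of small connectivity.

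Assume $\varepsilon<1$, and put $b=\lceil n_0^{2\gamma/(1+\gamma)}\rceil$. After padding with zeros, split $A$ into $B=\lceil n_0/b\rceil^2$ submatrices of size $b\times b$. We answer the queries in batches of $b$, using a new graph for each batch.

### The gadget for one submatrix

For a submatrix $A'$, take a bipartite graph with $4b+1$ vertices on each side. All indices range from $1$ to $b$.

- The left side contains $x_i,y'_i,p_i,q'_i$ and one spare vertex.
- The right side contains $x'_i,y_i,p'_i,q_i$ and one spare vertex.

The initial edges are $x_ix'_i$ and $y'_iy_i$ for all $i$, and $x_iy_j$ whenever $A'_{ij}=1$.

For the $t$-th query of the batch, let $u',v'$ be the corresponding parts of the vectors. Insert $p_tx'_i$ whenever $u'_i=1$, and $y'_jq_t$ whenever $v'_j=1$. To *close* the query in this gadget, insert $p_tp'_t$ and $q'_tq_t$.

Suppose all earlier queries are closed and query $t$ is not. The existing edges between a vertex and its primed copy form a matching of size
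$$k_t=2b+2(t-1).$$
This matching covers every non-isolated vertex except $p_t$ and $q_t$.

An augmenting path from $p_t$ must begin $p_t,x'_i,x_i,y_j,y'_j,q_{t'}$. If $t'<t$, it then reaches the dead end $q'_{t'}$. So the maximum matching has size $k_t+1$ if $u'^\top A'v'=1$, and size $k_t$ otherwise. After closing, its size is $k_t+2\le4b$.

### Combining the gadgets

Make the left side of each gadget a clique. Add one hub clique on $4b+1$ vertices, and join it completely to every right side.

Delete a set $S$ of at most $4b$ vertices. The surviving vertices of the hub and of all right sides form a connected graph. The surviving part of each left side is a nonempty clique. It is disconnected from the hub exactly when $S$ covers all bipartite edges of its gadget.

By König's theorem, the vertex connectivity is therefore the minimum of the gadgets' matching numbers. Every minimum vertex cut is a minimum vertex cover of a gadget attaining this minimum. It is nonempty, and any one of its vertices identifies that gadget.

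### Answering a query

Insert the edges for query $t$ in all gadgets. While the connectivity equals $k_t$, use the reported cut to identify a gadget, record that its product is $0$, and close the query in it.

This identifies exactly the gadgets with product $0$. So $u^\top Av=1$ if and only if some gadget was not identified. Finally, close the query in the remaining gadgets.

### The time bound

Each graph has
$$n=\Theta(Bb)=\Theta(n_0^2/b),\qquad m=\Theta(Bb^2)=\Theta(n_0^2),\qquad\kappa=4b=\Theta(n^\gamma),$$
where the last batch is padded to $b$ queries. The reduction itself takes $O(m)$ time per batch.

An algorithm with total time $O(m\kappa^{1-\varepsilon})$ would process all $O(n_0/b)$ batches in time $O(n_0^3b^{-\varepsilon})$. To control the error, run $O(\log n_0)$ independent copies of the reduction, stop any copy that exceeds its time bound, and take majority answers. Since $b$ is a fixed positive power of $n_0$, this contradicts the OMv conjecture. ∎

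## References

- [AKHR26] F. Adena, C. Kern, M. Henzinger, D. Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531, 2026.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
- [BLS23] J. van den Brand, Y. P. Liu, A. Sidford. Dynamic maxflow via dynamic interior point methods. STOC 2023.
- [BS80] J. L. Bentley, J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. J. Algorithms, 1980.
- [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- [CKL+24] L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, s-t shortest path, and minimum-cost flow. STOC 2024. arXiv:2311.18295.
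- [CMT26] J. Chuzhoy, R. Mosenzon, O. Trabelsi. Faster algorithms for global minimum vertex-cut in directed graphs. SODA 2026. arXiv:2512.24355.
- [Dah16] S. Dahlgaard. On the hardness of partially dynamic graph problems and connections to diameter. ICALP 2016.
- [FL12] J. Fakcharoenphol, B. Laekhanukit. An $O(\log^2k)$-approximation algorithm for the $k$-vertex connected spanning subgraph problem. SIAM J. Comput., 2012.
- [FLSW26] H. Fleischmann, J. Li, T. Saranurak, B. Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898, 2026.
- [FNY+20] S. Forster, D. Nanongkai, L. Yang, T. Saranurak, S. Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.
- [HKNS15] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015. arXiv:1511.06773.
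- [KMPS26] R. Kyng, S. Meierhans, M. Probst Gutenberg, A. Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.
- [KN05] G. Kortsarz, Z. Nutov. Approximating $k$-node connected subgraphs via critical graphs. SIAM J. Comput., 2005.
- [KP15] D. Kang, J. Payor. Flow rounding. arXiv:1507.08139, 2015.
- [LNP+21] J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak, S. Yingchareonthawornchai. Vertex connectivity in poly-logarithmic max-flows. STOC 2021.
- [NSY19] D. Nanongkai, T. Saranurak, S. Yingchareonthawornchai. Breaking quadratic time for small vertex connectivity and an approximation scheme. STOC 2019.
- [OZ14] L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
- [SXZ26] T. Saranurak, K. Xie, Z. Zhou. Incremental directed minimum cut by dynamizing Gabow's algorithm. arXiv:2608.16382, 2026.
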